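\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{equation}\textbf{(\theequation)}\ }

\title{The $u$-invariant of an affinoid variety over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an integral affinoid variety of dimension $m$ over a non-archimedean local field of odd residue characteristic. A basic arithmetic invariant of its field of meromorphic functions is the {\em $u$-invariant}, the largest dimension of an anisotropic quadratic form. We prove that it equals $2^{m+2}$, and that it is multiplied by $2^d$ in every finitely generated extension of transcendence degree $d$. This extends the theorem of Heath-Brown and Leep on $p$-adic function fields to analytic varieties of arbitrary dimension. The proof rests on a semi-stable reduction theorem for systems of quadratic forms over Tate algebras.
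\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a non-archimedean local field of odd residue characteristic $p$. The $u$-invariant $u(E)$ of a field $E$ is the supremum of the dimensions of the anisotropic quadratic forms over $E$. It is classical that $u(K)=4$, and one expects the field of functions on an $m$-dimensional variety over $K$ to have $u$-invariant $2^{m+2}$. For algebraic varieties this is known. In equal characteristic it follows from Tsen--Lang theory. For curves over $p$-adic fields it was proven by Parimala and Suresh \cite{PS}, and by Harbater, Hartmann and Krashen using patching \cite{HHK}. Leep \cite{Leep} deduced the general case from Heath-Brown's theorem that $r$ quadratic forms in more than $4r$ variables over a $p$-adic field have a non-trivial common zero if the residue field is large with respect to $r$ \cite{HB}.

Much less is known for analytic varieties. Mehmeti has extended patching to Berkovich curves and obtained local-global principles for quadratic forms that also apply to affinoid curves \cite{Meh1}. She points to higher dimensions as a natural next step, and has studied patching in a relative setting in \cite{Meh2}. Leep's argument does not carry over, because it expands the coefficients of a form as polynomials of bounded degree, and a field of meromorphic functions has infinite transcendence degree. Weierstrass preparation makes one variable algebraic, and has been used to compute $u$-invariants of power series fields in few variables \cite{CDLR,Hu}. However, it only applies to diagonal forms, and eliminating the algebraic variable produces systems that are not diagonal. We know of no published proof that the fraction field of the Tate algebra $\Q_p\langle y_1,\ldots,y_m\rangle$ has finite $u$-invariant for all $m$.

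In this paper we determine the exact value in every dimension. Let $E$ be a finitely generated extension, of transcendence degree $d$, of the fraction field of a strictly $K$-affinoid domain of dimension $m$. Our main result (Theorem \ref{thm-main}) is that
$$u(E)=2^{m+d+2}.$$
More precisely, any $r$ quadratic forms in more than $2^{m+d+2}r$ variables over $E$ acquire a non-trivial common zero after an extension of $K$ of odd degree.

Over $K$ itself, the method of Birch--Lewis--Murphy \cite{BLM} and Heath-Brown is to choose a minimal integral model of the system, find a smooth zero of its reduction by counting, and apply Hensel's lemma. Two difficulties arise in higher dimension. First, the model must be minimal along strata of every codimension. We achieve this by allowing models that are not locally free. Second, Hensel's lemma now requires a zero that is smooth along a whole affine space. We only construct such a zero after adjoining a formal parameter, by working at the vertex of the cone over the special fiber. The parameter is then specialized to an odd root of a uniformizer. The semi-stable reduction theorem ensures that the extra parameter costs nothing in the number of variables.

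Several ingredients are adapted from earlier work. Bounding the families of forms of small rank by means of a minimality condition is the key idea of \cite{HB}, where it is traced back to Davenport. The convexity argument in Lemma \ref{lem-kempf} is Kempf's \cite{Kempf}, the limits of local rings in Section \ref{sec-colength} are the cataproducts of Schoutens \cite{Sch}, and Theorem \ref{thm-ssred} is an analogue of Langton's theorem for sheaves \cite{Langton}.

The paper is organized as follows. Section \ref{sec-stab} introduces stability for systems over local rings and studies its behavior under base change. In Section \ref{sec-colength} we prove a uniform estimate for submodules of large colength and use it to construct models that are semi-stable at all primes. Section \ref{sec-red} contains the semi-stable reduction theorem. The main result is proven in Section \ref{sec-main}.

\subsection*{Notation and terminology}
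\para We write $O$ for the valuation ring of $K$, $t$ for a uniformizer and $k$ for the residue field. We set $y=(y_1,\ldots,y_m)$ and denote by $A=O\langle y\rangle$ the $t$-adic completion of $O[y]$, and by $F$ its fraction field. The ring $A$ is regular and excellent (by \cite{Val} in mixed characteristic, and because its Frobenius map is finite in equal characteristic).

\para All rings are Noetherian, and all their residue fields $\kappa$ have characteristic $0$ or $p$, with $[\kappa:\kappa^p]<\infty$ in the second case. We write $\m_R$ or $\m$ for the maximal ideal of a local ring $R$, and $\ell$ for length. For a submodule $L\subset M$ and $x\in R$ we set $(L:x)=\{u\in M\mid xu\in L\}$.

\para \label{par-andre} A ring morphism is {\em regular} if it is flat with geometrically regular fibers. We will use Andr\'e's theorem \cite{Andre}: a flat local morphism $R\to R'$ with geometrically regular closed fiber is regular if $R$ is excellent. We also recall that a regular local algebra $R$ over a field $\kappa$ of characteristic $p$, with residue field $\kappa'$, is geometrically regular if and only if the map of absolute differentials $\Omega_\kappa\otimes\kappa'\to\Omega_R\otimes\kappa'$ is injective \cite[Tag 07E5]{Stacks}.

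\section{Stability of systems of quadratic forms}\label{sec-stab}

\para A {\em system} $(M,N)$ over a ring $R$ is a symmetric bilinear map $b:M\times M\to N$ of finitely generated $R$-modules whose image generates $N$. For submodules $L,L'$ of $M$, we denote by $LL'$ the submodule generated by $b(L,L')$. Thus $N=M^2$, and every submodule $L$ defines a system $(L,L^2)$. Systems have an obvious base change. If $R$ is local, a {\em chain} is a sequence $L_0\subset L_1\subset\cdots$ of submodules of finite colength in $M$ such that $L_a=M$ for large $a$.

\begin{definition}[Stability]
Let $(M,N)$ be a system over a local ring and let $w>0$ be a real number. For a submodule $L$ of finite colength and a chain $L_\bullet$, we set
\begin{align*}
\delta_w(L)&=w\,\ell(N/L^2)-\ell(M/L),\\
\Delta_w(L_\bullet)&=w\sum_{j\geq0}\ell\Big(N\Big/\sum_{a+a'=j}L_aL_{a'}\Big)-2\sum_{a\geq0}\ell(M/L_a).
\end{align*}
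The system is {\em $w$-stable} if $\delta_w(L)\leq0$ for all $L$, and {\em $w$-semi-stable} if $\Delta_w(L_\bullet)\leq 0$ for all $L_\bullet$. A chain with $\Delta_w>0$ is called {\em destabilizing}.

A system over an arbitrary ring is {\em $v$-balanced} at a prime $P$ if its localization at $P$ is $(v/2^{\hgt P})$-semi-stable.
\end{definition}

\para \label{par-basic} The following facts are immediate.
\begin{enumerate}
\item A $w$-stable system is $w$-semi-stable, since $\sum_{a+a'=j}L_aL_{a'}\supset L_{\lfloor j/2\rfloor}^2$. Both properties pass from $R$ to its quotients.
\item If $L$ maximizes $\delta_w$, then $(L,L^2)$ is $w$-stable.
\item The value of $\Delta_w$ on a given chain can be computed modulo a large power of $\m$. The values of $\delta_w$ and $\Delta_w$ are preserved by flat local base change $R\to R'$ with $\m_RR'=\m_{R'}$.
\item We have $\Delta_w(L_0,L_1,\ldots)\leq2\delta_w(L_0)+\Delta_w(L_1,L_2,\ldots)$.
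\end{enumerate}

\begin{lemma}\label{lem-slice}
Let $(M,N)$ be a system over a local ring, let $x\in\m$, and denote images modulo $x$ by a bar.
\begin{enumerate}
\item For every $L$ of finite colength, $\delta_{w/2}(L)\leq\delta_w(\overline L)+\delta_{w/2}(L:x)$.
\item If $(\overline M,\overline N)$ is $w$-semi-stable, then $(M,N)$ is $w/2$-stable.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\ell(M/L)=\ell(\overline M/\overline L)+\ell(M/(L:x))$, and likewise for submodules of $N$. Applying this twice to $L^2$, and using $(L:x)^2\subset(L^2:x^2)$, gives (1). By iteration,
\begin{equation}\label{eq-layers}
\ell(M/L)=\sum_{a\geq0}\ell\big(\overline M/\overline{(L:x^a)}\big),
\end{equation}
and likewise for $L^2$. Since $(L:x^a)(L:x^{a'})\subset(L^2:x^{a+a'})$, the number $2\delta_{w/2}(L)$ is at most the value of $\Delta_w$ on the chain $\overline{(L:x^a)}$. This proves (2).
\end{proof}

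\begin{lemma}\label{lem-kempf}
Semi-stability is preserved by essentially \'etale local base change $R\to R'$.
\end{lemma}
\begin{proof}
By \eqref{par-basic} we may assume that $R$ is Artinian and that $R'$ is finite and Galois over $R$. For a system over an Artinian local ring, consider pairs of increasing, right continuous, exhaustive filtrations by submodules $(L_s)_{s\in\R}$ of $M$ and $(Q_s)_{s\in\R}$ of $N$, which vanish for $s<0$ and satisfy $L_sL_{s'}\subset Q_{s+s'}$. Let $\alpha_1\leq\alpha_2\leq\cdots$ and $\beta_1\leq\beta_2\leq\cdots$ be their jumps, counted with lengths, and set $\Delta=w\sum\beta_j-2\sum\alpha_i$.

Refining the filtrations to composition series shows that the possible vectors $(\alpha,\beta)$ form a finite union of closed rational polyhedral cones. Indeed, apart from non-negativity and monotonicity, the conditions have the form $\beta_j\leq\alpha_i+\alpha_{i'}$. If some pair has $\Delta>0$, then so does a pair with integer jumps. Thus the system is $w$-semi-stable if and only if $\Delta\leq0$ on all pairs.

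Suppose that $\Delta>0$ on some pair over $R'$. Then $\Theta=\sum\alpha_i^2+\sum\beta_j^2-\Delta$ attains a negative minimum. We claim that the minimizer is unique. Given two pairs $(L,Q)$ and $(L',Q')$, set
$$L''_s=\sum_{\sigma+\sigma'=2s}L_\sigma\cap L'_{\sigma'}$$
and define $Q''$ in the same way. Then $(L'',Q'')$ is again a pair. The bigraded module attached to $L$ and $L'$ matches the jumps of $L$ with those of $L'$, and the jumps of $L''$ are the averages of the matched jumps. The matched jumps all agree only if $L=L'$. The same holds for $Q$, so the claim follows from the strict convexity of $\Theta$. The minimizer is therefore Galois invariant, and descends to a pair over $R$ with $\Delta>0$.
\end{proof}

\begin{prop}\label{prop-bc}
Let $R\to R'$ be a regular morphism, and let $P'$ be a prime of $R'$ above a prime $P$ of $R$. If a system is $v$-balanced at $P$, then its base change is $v$-balanced at $P'$.
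\end{prop}
\begin{proof}
We may assume that the morphism is local, with closed fiber of dimension $e$. We must show that a $w$-semi-stable system becomes $w/2^e$-semi-stable.

Suppose first that $R'$ is a localization of $R[z]$. If $e=0$, we attach to a submodule of finite colength in $M\otimes R'$ the module of leading coefficients of its preimage in $M[z]$, and we do the same for $N$. This preserves colengths, and the product of two such modules is contained in the module attached to the product. Hence a destabilizing chain over $R'$ gives one over $R$.

If $e=1$, let $L$ be the preimage in $M[z]$ of a submodule of finite colength. The lengths of $M[z]/L$ and $N[z]/L^2$ over $R$ are the same multiple of their lengths over $R'$. Let $L_a\subset M$ consist of the coefficients of $z^a$ in the elements of $L$ of degree at most $a$. These modules form a chain, and
$$\ell_R(M[z]/L)=\sum_a\ell(M/L_a),\qquad \ell_R(N[z]/L^2)\leq\sum_j\ell\Big(N\Big/\sum_{a+a'=j}L_aL_{a'}\Big).$$
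So the system becomes $w/2$-stable. Together with Lemma \ref{lem-kempf}, this proves the proposition when $R'$ is essentially smooth over $R$.

In general, suppose that there is a destabilizing chain over $R'$, and hence over $B=R'/\m^T$ for some $T\geq2$. Let $\kappa\subset\kappa'$ be the residue fields. We claim that every finite subset $\mathcal E$ of $B$ lies in an Artinian local $R$-subalgebra $B_0$, with residue field finitely generated over $\kappa$, such that $B$ is flat over $B_0$ and $\m_{B_0}B=\m_B$. In residue characteristic zero this is clear, by choosing compatible coefficient fields.

In residue characteristic $p$, write $B=\Lambda[Y]/I$, where $\Lambda$ is a Cohen ring of $\kappa'$, $Y$ is a finite set of variables and $I\supset(p,Y)^T$. Set $q=p^T$. The $q$-th power of an element of $B$ or $\Lambda/p^T$ only depends on its residue class. The image of $R$ in $B$ is generated by its $q$-th powers and finitely many other elements, which we add to $\mathcal E$. The ring $\Lambda/p^T$ is generated by its $q$-th powers and by lifts $\xi_j$ of a $p$-basis of $\kappa'$. A set of generators of $I$ and a set of preimages of $\mathcal E$ thus involve finitely many $\xi_j$ and the $q$-th powers of finitely many further elements. Let $\kappa_0$ be the field generated over $\kappa$ by the residues of all these elements. The residues of these $\xi_j$ are part of a $p$-basis of $\kappa_0$, so there is a Cohen ring $\Lambda_0\subset\Lambda$ of $\kappa_0$ that contains them. Then $I$ is generated by an ideal $I_0\supset(p,Y)^T$ of $\Lambda_0[Y]$, and $B_0=\Lambda_0[Y]/I_0$ proves the claim.

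For suitable $\mathcal E$, our chain descends to a destabilizing chain over $B_0$. Write $B_0$ as a quotient of a local ring $C_0$ of a polynomial ring over $R$. Choose elements of the kernel that map to a basis of the kernel of the map between the cotangent spaces of the closed fibers, and let $C$ be the quotient of $C_0$ by these elements. Then $C$ is flat over $R$, and its closed fiber is regular of dimension $e$. This fiber is geometrically regular, because the injective map in \eqref{par-andre} for the closed fiber of $R'$ factors through the one for $C$. Hence $C$ is essentially smooth over $R$. The system is therefore $w/2^e$-semi-stable over $C$, and over its quotient $B_0$. This is a contradiction.
\end{proof}

\section{Submodules of large colength}\label{sec-colength}

\para \label{par-limit} We fix a non-principal ultrafilter on $\N$, to which ``almost all'' will refer. Let $R_i$, $i\in\N$, be regular local rings of dimension $n$ whose residue fields have the same characteristic and bounded degree of imperfection. Their {\em limit} $R$ is the inverse limit over $j$ of the ultraproducts of the rings $R_i/\m^j$. It is a complete regular local ring of dimension $n$, since its associated graded ring is a polynomial ring in $n$ variables.

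Let $(M_i,N_i)$ be systems over $R_i$ whose modules have presentations of bounded size. The same construction gives a limit system $(M,N)$ over $R$. The limit of submodules $L_i\subset M_i$ is the submodule $L$ generated by the image of $\prod L_i$, and similarly in $N$. The module $M/(L+\m^jM)$ is the ultraproduct of the modules $M_i/(L_i+\m^jM_i)$. By Nakayama's lemma, for every integer $c$ we have $\ell(M/L)\leq c$ if and only if $\ell(M_i/L_i)\leq c$ for almost all $i$. The limit of products $L_iL'_i$ contains $LL'$.

\para \label{par-sigma} Given submodules $L^{(0)}\supset\cdots\supset L^{(B)}$ of $M$ and a non-empty subset $\Sigma$ of $\{0,\ldots,B\}^2$, we set
$$Q_\Sigma=\sum_{(c,c')\in\Sigma}L^{(c)}L^{(c')}.$$
If $(d_a)_{a\geq 0}$ is a non-increasing sequence in $\{0,\ldots,B\}$, we set $\Sigma(j)=\{(d_a,d_{a'})\mid a+a'\leq j\}$. These sets increase with $j$, and
$$\sum_{a+a'=j}L^{(d_a)}L^{(d_{a'})}=Q_{\Sigma(j)}.$$
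Note that the finite list of modules $Q_\Sigma$ does not depend on the sequence $(d_a)$.

\begin{prop}\label{prop-large}
In the situation of \eqref{par-limit}, assume that $(M,N)$ is $v$-balanced at every non-maximal prime of $R$, and let $w<v/2^n$. Then there is an integer $B$ such that, for almost all $i$, every submodule $L\subset M_i$ of finite colength greater than $B$ satisfies $\delta_w(L)\leq0$.
\end{prop}
\begin{proof}
We use induction on $n$. For $n=0$ the lengths of the $M_i$ are bounded and there is nothing to prove. Let $n\geq1$ and choose $w'$ with $w<w'<v/2^n$. It suffices to find a constant that bounds $\delta_{w'}$ from above on $M_i$ for almost all $i$.

We first choose a generic hypersurface. Let $x_{i1},\ldots,x_{in}$ generate $\m_{R_i}$. Let $R_i'$ be the localization of $R_i[z_1,\ldots,z_n]$ at the prime generated by $\m_{R_i}$, and set $x_i=\sum_j z_jx_{ij}$. Denote the limits by $R'$ and $x$, and let $R(z)$ be the corresponding localization of $R[z]$. The morphism $R(z)\to R'$ sends a regular system of parameters to another one, and its residue extension is separable. It is therefore regular, by \eqref{par-andre}. Moreover, $R[z]/(x)$ is smooth over $R$ away from the closed point. By Proposition \ref{prop-bc}, the limit systems over $R'$ and $R'/(x)$ are $v$-balanced at all non-maximal primes.

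By \eqref{par-basic} we may replace $R_i$ by $R_i'$. The induction hypothesis for the rings $R_i/(x_i)$ then yields an integer $B$ such that, for almost all $i$, the function $\delta_{2w'}$ is non-positive on submodules of colength greater than $B$ in $\overline M_i=M_i/x_iM_i$.

Suppose that the required bound does not exist. Then there are submodules $L_i\subset M_i$ such that $\delta_{w'}(L_i)$ tends to infinity along the ultrafilter. By Lemma \ref{lem-slice}(1), we may replace $L_i$ by $(L_i:x_i)$ until $\ell(\overline M_i/\overline L_i)\leq B$. Set
$$\lambda_i=\ell(M_i/L_i),\qquad d_{i,a}=\ell\big(\overline M_i/\overline{(L_i:x_i^a)}\big),$$
so that $\sum_ad_{i,a}=\lambda_i$ by \eqref{eq-layers}. For $0\leq c\leq B$, let $L_i^{(c)}=(L_i:x_i^a)$, where $a$ is minimal with $d_{i,a}\leq c$. Let $L^{(c)}$ be the limit of these modules. We use the notation $Q_{i,\Sigma}$, $Q_\Sigma$ and $\Sigma_i(j)$ of \eqref{par-sigma}.

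For a finitely generated $R$-module $G$ with $\ell(G/xG)<\infty$, consider the multiplicity
$$\mu(G)=\lim_{T\to\infty}\frac{\ell(G/x^TG)}{T}=\sum_P\ell(G_P)\,\ell(R/(P,x)),$$
where $P$ runs over the primes of height $n-1$ that do not contain $x$. We have $\mu(M/L^{(c)})\leq\ell(M/(L^{(c)}+xM))\leq c$. For fixed $i$, we apply semi-stability at each $P$ to the chain $a\mapsto L_P^{(d_{i,a})}$ and sum over $P$. This gives
\begin{equation}\label{eq-mult}
\sum_{j\geq0}\mu(N/Q_{\Sigma_i(j)})\leq\frac{2^n}{v}\lambda_i.
\end{equation}

Fix $\varepsilon>0$, and choose $T$ such that $\ell(N/(Q_\Sigma+x^TN))\leq T(\mu(N/Q_\Sigma)+\varepsilon)$ for all $\Sigma$. By \eqref{par-limit}, the same bound holds for $\ell(N_i/(Q_{i,\Sigma}+x_i^TN_i))$ for almost all $i$. For these $i$ and every $h\geq0$, it follows that
\begin{equation}\label{eq-run}
\ell\big(N_i/(Q_{i,\Sigma}+x_i^hN_i)\big)\leq(h+T)\big(\mu(N/Q_\Sigma)+\varepsilon\big).
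\end{equation}

Now $L_i^2$ contains $x_i^{2\lambda_i}N_i$ and all the modules $x_i^jQ_{i,\Sigma_i(j)}$. Divide the range $0\leq j<2\lambda_i$ into at most $(B+1)^2$ intervals on which $\Sigma_i(j)$ is constant. An interval with $h$ elements and value $\Sigma$ corresponds to a subquotient of the $x_i$-adic filtration on $N_i/L_i^2$, and this subquotient is a quotient of the module in \eqref{eq-run}. Summing over the intervals and using \eqref{eq-mult}, we find
$$\ell(N_i/L_i^2)\leq(2^n/v+2\varepsilon)\lambda_i+C$$
with $C$ independent of $i$. For small $\varepsilon$ this bounds $\delta_{w'}(L_i)$, a contradiction.
\end{proof}

\begin{cor}\label{cor-large}
Let $R$ be an excellent regular local ring of dimension $n$, let $(M,N)$ be $v$-balanced at all non-maximal primes, and let $w<v/2^n$. Then $\delta_w(L)\leq0$ for all $L$ of sufficiently large finite colength, and $\delta_w$ attains a maximum.
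\end{cor}
\begin{proof}
The morphism from $R$ to the limit of the constant sequence is regular by \eqref{par-andre}, because an ultrapower of a field is separable over it. Propositions \ref{prop-bc} and \ref{prop-large} give the first assertion. The second follows because $\delta_w(M)=0$ and $\delta_w$ takes finitely many values on submodules of bounded colength.
\end{proof}

\para \label{par-ring} In the rest of this section, $R$ is an excellent regular domain of finite dimension that either contains $\Q$, or has characteristic $p$ and finite Frobenius map.

\begin{lemma}\label{lem-finite}
Let $(M,N)$ be a system over $R$ that is $v$-balanced at all primes of height less than $n$, and let $v'<v$. Then it is $v'$-balanced at all but finitely many primes of height $n$.
\end{lemma}
\begin{proof}
Suppose that it fails to be $v'$-balanced at distinct primes $P_i$, $i\in\N$, of height $n$. Let $R_\infty$ be the limit of the rings $R_{P_i}$, and let $P$ be the prime consisting of the elements that lie in almost all $P_i$. Then $P\subsetneq P_i$ for almost all $i$, so that $\hgt P<n$.

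We claim that $R_P\to R_\infty$ is regular. By excellence, $R/P$ is regular at almost all $P_i$. Thus a regular system of parameters of $R_P$ is part of one in almost all $R_{P_i}$, and hence in $R_\infty$. It follows that the morphism is flat with regular closed fiber. In characteristic $p$, the derivations dual to a $p$-basis of the fraction field of $R/P$ preserve almost all the rings $(R/P)_{P_i}$. They induce derivations of the closed fiber, which is therefore geometrically regular. The claim now follows from \eqref{par-andre}. Consequently, the system is $v$-balanced at every prime of $R_\infty$.

Set $w=v'/2^n$ and choose a destabilizing chain $L_{i,\bullet}$ at each $P_i$. By Proposition \ref{prop-large} and \eqref{par-basic}(4), we may assume that the colengths $d_{i,a}$ of its members are at most $B$, independently of $i$. Let $L_i^{(c)}$ be the first member of colength at most $c$, so that $L_{i,a}=L_i^{(d_{i,a})}$. The limit $L^{(c)}$ has colength at most $c$. For almost all $i$ and all $\Sigma$, the colength of $Q_\Sigma$ is at least that of $Q_{i,\Sigma}$. For such an $i$, the chain $a\mapsto L^{(d_{i,a})}$ is destabilizing over $R_\infty$. This is a contradiction.
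\end{proof}

\begin{prop}\label{prop-model}
Let $(M,N)$ be a system over $R$ that is $v$-balanced on a subset $U$ of $\Spec R$ that is stable under generization, and let $v'<v$. Then there is a submodule $L\subset M$, equal to $M$ at the points of $U$, such that $(L,L^2)$ is $v'$-balanced at every prime. Given a maximal ideal $\m\notin U$, we can arrange that $(L,L^2)$ is $(v'/2^{\hgt\m})$-stable at $\m$.
\end{prop}
\begin{proof}
Choose $v=v_{-1}>v_0>v_1>\cdots>v'$. Suppose that we have constructed $L$, equal to $M$ on $U$, such that $(L,L^2)$ is $v_{n-1}$-balanced in height less than $n$. Consider the primes of height $n$ where it is not $v_n$-balanced, together with $\m$ if $\hgt\m=n$. They lie outside $U$, and their number is finite by Lemma \ref{lem-finite}.

At each of these primes $P$, Corollary \ref{cor-large} provides a submodule of $L_P$ that maximizes $\delta_{v_n/2^n}$. It defines a $(v_n/2^n)$-stable system. We replace $L$ by the intersection of the preimages of these submodules. This has the prescribed localizations at the primes $P$, and does not change $L$ on $U$ or at the other primes of height at most $n$. The result follows by induction on $n$.
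\end{proof}

\section{Semi-stable reduction}\label{sec-red}

\para Throughout this section, $(V,W)$ is a system over the Tate algebra $A[1/t]$. The reduction of a single lattice in $V$ need not be as stable as $V$: for a form $q_0\perp tq_1$, it only sees part of the variables. We therefore work with periodic filtrations by lattices, which retain all the residue forms.

\begin{definition}[Lattice filtration]
A {\em lattice filtration of level $D$} is a decreasing family $(M_s)_{s\in\R}$ of finitely generated $A$-submodules with union $V$, such that $M_{s+1}=tM_s$ and $M_s=M_{\lceil Ds\rceil/D}$. Here $D$ is a positive integer. It induces a lattice filtration $N_s=\sum_{a+a'\geq s}M_aM_{a'}$ of level $D$ on $W$. Its {\em reduction} is the system $(\gr M,\gr N)$, where $\gr M=\bigoplus_sM_s/M_{>s}$. This is a graded system over
$$S=k[y][\tau,\tau^{-1}],$$
with $\tau$ acting as multiplication by $t$.
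\end{definition}

\para \label{par-rees} To a lattice filtration of level $D$ we attach the Rees modules
$$\cM=\bigoplus_{j\in\Z}M_{j/D}h^{-j}\subset V[h,h^{-1}],\qquad \cN=\bigoplus_{j\in\Z}N_{j/D}h^{-j}\subset W[h,h^{-1}].$$
They form a system over the excellent regular ring $\cA=A[h,\tau,\tau^{-1}]/(t-h^D\tau)$. Modulo $h$, this system is the reduction. After inverting $h$, it is the base change of $(V,W)$ to $A[1/t][h,h^{-1}]$.

\begin{lemma}\label{lem-hom}
Let $P$ be a prime of $k[y]$. If the reduction is $v$-balanced at $PS$, then it is $v$-balanced at every prime $P'$ of $S$ above $P$.
\end{lemma}
\begin{proof}
Consider the two smooth morphisms $S\to S[z,z^{-1}]$ given by $\tau\mapsto\tau$ and $\tau\mapsto z^D\tau$. The grading identifies the two base changes of the reduction. The prime $P'[z,z^{-1}]$ lies above $PS$ for the second morphism, so the base change is $v$-balanced there by Proposition \ref{prop-bc}. This property descends to $P'$ along the first morphism, by \eqref{par-basic}(3).
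\end{proof}

\begin{theorem}\label{thm-ssred}
Assume that $(V,W)$ is $v$-balanced at every prime of $A[1/t]$, and let $v'<v$. Then $V$ has a lattice filtration whose reduction is $v'$-balanced at every prime of $S$.
\end{theorem}
\begin{proof}
Choose $v=v_{-1}>v_0>\cdots>v_m=v'$, and start from any lattice filtration. Suppose that $M$ has level $D_0$ and that its reduction is $v_{n-1}$-balanced above all primes of $k[y]$ of height less than $n$. By Lemma \ref{lem-finite}, it is $v_n$-balanced at $PS$ for all but finitely many primes $P$ of height $n$. By Lemma \ref{lem-hom}, it suffices to repair one such prime $P$ without changing $M$ outside $V(P)$.

We view $P$ as a prime of $A$, compute lengths of $A$-modules at $P$, and set $w=v_n/2^n$. A {\em modification} is a lattice filtration $M'$, of any level, such that each $M'_s$ is the preimage in $M_s$ of a submodule of finite colength in $(M_s)_P$. We set
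$$\lambda(s)=\ell(M_s/M'_s),\qquad\Psi(M')=\int_0^1\big(w\,\ell(N_s/N'_s)-2\lambda(s)\big)\,ds.$$
If $D$ is a common level of $M$ and $M'$, then
\begin{equation}\label{eq-psi}
\Psi(M')=\frac2D\,\delta_{w/2}(\cM'),
\end{equation}
where the right hand side is computed at the prime $(P,h)$ of $\cA$. We will show in three steps that $\Psi$ attains a maximum, and in a fourth that a maximizer has the required property.

\smallskip
{\em Step 1: bounding the colength in the reduction.} By Corollary \ref{cor-large}, there is an integer $B$ such that $\delta_w\leq0$ on submodules of colength greater than $B$ in $(\gr M)_{PS}$. The module $(\cM':h)$ is the Rees module of the modification $M_s\cap M'_{s-1/D}$. By \eqref{eq-psi} and Lemma \ref{lem-slice}(1), it is therefore enough to consider modifications with $\Psi(M')\geq0$ and
\begin{equation}\label{eq-cross}
\sum_{0\leq s<1}\ell\big(M_s/(M'_s+M_{>s})\big)\leq B.
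\end{equation}

\smallskip
{\em Step 2: bounding $\lambda$.} The function $\lambda$ is a periodic step function, and its drop $\lambda(s)-\lambda(s^+)$ is at most the term indexed by $s$ in \eqref{eq-cross}. Hence any two of its values differ by at most $B$.

The Rees system of $M$ of level $D_0$ is $v_{n-1}$-balanced at all primes strictly contained in $(P,h)$. This follows from Proposition \ref{prop-bc} for primes that do not contain $h$, and from Lemma \ref{lem-slice}(2) for the others. Choose $w'$ with $w<w'<v_{n-1}/2^n$. By Corollary \ref{cor-large}, the function $\delta_{w'/2}$ is bounded above on this system at $(P,h)$. We apply this to the modification $M''_s=M'_{\lceil D_0s\rceil/D_0}$, which has level $D_0$. It satisfies $N''_s\subset N'_s$ and $\ell(M_s/M''_s)\leq\lambda(s)+B$. Therefore
$$w'\int_0^1\ell(N_s/N'_s)\,ds\leq2\int_0^1\lambda(s)\,ds+C_0$$
with $C_0$ independent of $M'$. Since $\Psi(M')\geq0$ and $w<w'$, the integral of $\lambda$ is bounded. Thus $\lambda<C$ everywhere, for an integer $C$ independent of $M'$.

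\smallskip
{\em Step 3: bounding the level.} On each interval $((j-1)/D_0,j/D_0]$, the module $M_s$ is constant and $M'_s$ takes at most $C$ values. Set $g=CD_0$. Allowing repetitions, we can write $M'_s=M^{(i)}$ for $\sigma_{i-1}<s\leq\sigma_i$, where $i\in\Z$, $M^{(i+g)}=tM^{(i)}$ and
$$\sigma_{i-1}\leq\sigma_i,\qquad\sigma_{i+g}=\sigma_i+1,\qquad\sigma_{jC}=j/D_0.$$
These conditions on $\sigma$ define a compact rational polytope $\Pi$. We keep the modules $M^{(i)}$ fixed and let $\sigma$ vary in $\Pi$. Every rational point gives a modification with $\lambda<C$, for which
$$N'_s=\sum_{\sigma_i+\sigma_j\geq s}M^{(i)}M^{(j)}.$$
For $0<s\leq1$, only the indices with $|i|,|j|\leq g$ are needed. It follows that $\Psi$ defines a continuous function on $\Pi$ that is affine on each cell of the subdivision by the hyperplanes $\sigma_i+\sigma_j=\sigma_{i'}+\sigma_{j'}$, with indices in this range. Its maximum on $\Pi$ is attained at a vertex of the subdivision.

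The vertices are rational and independent of $M'$. We may thus restrict to modifications of one fixed level with $\lambda<C$. On these, $\Psi$ takes finitely many values, so that it attains a maximum.

\smallskip
{\em Step 4: a maximizer has semi-stable reduction.} We replace $M$ by a maximizer, of level $D$, say. Then $\Psi\leq0$ on all modifications of $M$. Suppose that $(\gr M)_{PS}$ has a chain $G_\bullet$ with $\Delta_w(G_\bullet)>0$. We take the preimages of its members in $\gr M\otimes_AA_P$ and pass to their modules of top degree components. As in the proof of Proposition \ref{prop-bc}, this preserves colengths and does not decrease $\Delta_w$. So we may assume that each $G_a=\bigoplus_\sigma G_{a,\sigma}$ is graded.

Choose $a_0$ such that $G_{a_0}$ is the whole module, choose an integer $T>2a_0$, and set $\eta=1/(DT)$. We define a modification of level $DT$ by letting $M'_{\sigma-a\eta}$ be the preimage of $G_{a,\sigma}$ in $M_\sigma$, for $\sigma\in(1/D)\Z$ and $0\leq a<T$. For $0\leq j<T$, the image of $N'_{\sigma-j\eta}$ in $N_\sigma/N_{>\sigma}$ is then contained, locally at $P$, in $\sum_{a+a'=j}G_aG_{a'}$. Hence $\Psi(M')\geq\eta\,\Delta_w(G_\bullet)>0$, a contradiction.
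\end{proof}

\section{The $u$-invariant of an affinoid variety}\label{sec-main}

\para A {\em smooth zero} of a system $(M,N)$ is an element $u\in M$ such that $b(u,u)=0$ and $b(u,M)=N$. We need a criterion for the existence of smooth zeros, and a form of Hensel's lemma. Both use that $p$ is odd.

\begin{lemma}\label{lem-count}
Let $\kappa$ be an infinite algebraic extension of $k$. If $w>2$, then every $w$-stable system $(M,N)$ over $\kappa$ has a smooth zero.
\end{lemma}
\begin{proof}
For linear forms $\alpha,\beta$ on $N$, let $L(\alpha)$ be the radical of $\alpha\circ b$, and let $L(\alpha,\beta)$ be the radical of the restriction of $\beta\circ b$ to $L(\alpha)$. Let $X_{\rho,\rho'}$ be the variety of pairs $(\alpha,\beta)$ such that $L(\alpha)$ has codimension $\rho$ in $M$ and $L(\alpha,\beta)$ has codimension $\rho'$ in $L(\alpha)$. Since $N=M^2$, the variety $X_{0,0}$ is the origin.

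A tangent vector to a family of symmetric forms of constant rank vanishes on the radical. Thus, if $(\dot\alpha,\dot\beta)$ is tangent to $X_{\rho,\rho'}$ at a $\kappa$-point $(\alpha,\beta)$, then $\dot\alpha$ vanishes on $L(\alpha)^2$. If moreover $\dot\alpha=0$, then $\dot\beta$ vanishes on $L(\alpha,\beta)^2$. By stability, the tangent space has dimension at most $\rho/w+(\rho+\rho')/w$. The Zariski closure of $X_{\rho,\rho'}(\kappa)$ therefore has dimension at most $(2\rho+\rho')/w$.

We descend the system to a finite field and count points over $\mathbb F_q\subset\kappa$ as $q\to\infty$. Let $\psi$ be a non-trivial additive character of $\mathbb F_q$, and set $n=\dim M$ and $r=\dim N$. The number of $u\in L(\alpha)$ with $b(u,u)=0$ is
$$Z(\alpha)=q^{-r}\sum_\beta\sum_{u\in L(\alpha)}\psi(\beta(b(u,u))).$$
On $X_{\rho,\rho'}$, the inner Gauss sum has absolute value $q^{n-\rho-\rho'/2}$. Hence the terms indexed by $X_{\rho,\rho'}(\mathbb F_q)$ have total absolute value
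$$O\big(q^{\,n-r-(2\rho+\rho')(1/2-1/w)}\big).$$
It follows that $Z(0)\sim q^{n-r}$ and $\sum_{\alpha\neq0}Z(\alpha)=o(q^{n-r})$. For large $q$, there is a zero that lies in no $L(\alpha)$ with $\alpha\neq0$. Such a zero is smooth.
\end{proof}

\begin{lemma}\label{lem-hensel}
Let $(M,N)$ be a system over an $I$-adically complete ring $R$ in which $2$ is invertible. Let $f\in R$ and $u\in M$ satisfy $fN\subset b(u,M)$ and $b(u,u)\in f^2IN$. Then there is an element $u'\in M$ with $b(u',u')=0$ and $fN\subset b(u',M)$.
\end{lemma}
\begin{proof}
By Nakayama's lemma, the condition $fN\subset b(u,M)$ only depends on $u$ modulo $fIM$. If $b(u,u)\in f^2I^jN$, choose $u_1\in fI^jM$ with $2b(u,u_1)=-b(u,u)$. Then $b(u+u_1,u+u_1)\in f^2I^{2j}N$. We iterate and pass to the limit.
\end{proof}

\begin{prop}\label{prop-tate}
Let $\nu$ be a positive integer. Any $r$ quadratic forms in $n>2^{m+2}r$ variables over $F$ have a non-trivial common zero over $F\otimes_KK'$, for some finite extension $K'$ of $K$ of degree prime to $\nu$.
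\end{prop}
\begin{proof}
Choose real numbers $n/r>v_0>v_1>v_2>v_3>2^{m+2}$. The forms define a system $(F^n,N)$ over $F$ with $N\subset F^r$. Since $\delta_{v_0}(0)<0=\delta_{v_0}(F^n)$, a subspace $L$ that maximizes $\delta_{v_0}$ is non-zero. The system $(L,L^2)$ is $v_0$-stable, and we may assume that $L^2\neq0$.

We apply Proposition \ref{prop-model} over $A[1/t]$, with $U$ the generic point. This yields a finitely generated submodule $V$ spanning $L$ such that $(V,W)$, with $W=V^2\neq0$, is $v_1$-balanced at every prime. By Theorem \ref{thm-ssred}, there is a lattice filtration $M$ on $V$, of some level $D$, whose reduction is $v_2$-balanced at every prime of $S$.

Let $\kappa$ be the compositum of the finite extensions of $k$ of degree prime to $\nu$. We set $x_0=\tau$ and $x_i=\tau y_i$ for $1\leq i\leq m$, so that
$$S\otimes_k\kappa=\kappa[x_0,\ldots,x_m][1/x_0].$$
By Propositions \ref{prop-bc} and \ref{prop-model}, the base change of the reduction to this ring extends to a system over $\kappa[x_0,\ldots,x_m]$ that is $(v_3/2^{m+1})$-stable at the origin. Since $v_3/2^{m+1}>2$, its fiber at the origin has a smooth zero, by Lemma \ref{lem-count}. Lemma \ref{lem-hensel}, with $f=1$, gives a smooth zero over $\kappa[[x_0,\ldots,x_m]]$. This ring is contained in $\kappa[y][[\tau]]$. We conclude that $(\gr M,\gr N)$ has a smooth zero over $\kappa[y][[\tau]][1/\tau]$.

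We now truncate this zero and lift it to the Rees system \eqref{par-rees}. Let $\cM_0$ be a finitely generated $A[h,\tau]$-submodule of $\cM$ with $\cM_0[1/\tau]=\cM$, and let $n_1,\ldots,n_g$ generate $\cN_0=\cM_0^2$ over $A[h,\tau]$. The images of $\cM_0$ and $\cN_0$ in $\gr M$ and $\gr N$ are finitely generated $k[y,\tau]$-modules without $\tau$-torsion. Consider their base changes to $\kappa[y][[\tau]]$. After clearing denominators in the smooth zero, we find there an integer $c\geq0$ and elements $u,e_1,\ldots,e_g$ with $b(u,u)=0$ and $b(u,e_j)=\tau^cn_j$.

Modulo $\tau^{2c+1}$, these elements are defined over a finite subextension of $\kappa/k$. We extend scalars to the corresponding unramified extension of $K$, whose degree is prime to $\nu$, and keep the same notation. Lifting, we obtain $u,e_1,\ldots,e_g\in\cM_0$ and an integer $c'\geq0$ such that
\begin{equation}\label{eq-approx}
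b(u,u),\quad b(u,e_j)-\tau^cn_j\quad\text{lie in}\quad\tau^{2c+1}\cN_0+h\tau^{-c'}\cN_0.
\end{equation}

Choose a multiple $a$ of $\nu$ with $a\geq2c+1+c'$, and set $K'=K(\pi)$ with $\pi^{1+aD}=t$. The degree of $K'$ over $K$ is prime to $\nu$. We specialize $h$ to $\pi^a$. Then $\tau=t/h^D$ specializes to $\pi$. Let $M'$ and $N'$ be the $A[\pi]$-modules spanned by the images of $\cM_0$ and $\cN_0$ in $V\otimes_KK'$ and $W\otimes_KK'$. They form a system over the $\pi$-adically complete ring $A[\pi]$, and $N'\neq0$ because it spans $W\otimes_KK'$. By \eqref{eq-approx} and Nakayama's lemma, the image of $u$ satisfies
$$b(u,u)\in\pi^{2c+1}N',\qquad\pi^cN'\subset b(u,M').$$
Lemma \ref{lem-hensel} provides $u'\in M'$ with $b(u',u')=0$ and $b(u',M')\neq0$. Since $M'\subset(F\otimes_KK')^n$, this is a non-trivial common zero of the given forms.
\end{proof}

\begin{theorem}\label{thm-main}
Let $K$ be a non-archimedean local field of odd residue characteristic. Let $E$ be a finitely generated extension, of transcendence degree $d$, of the fraction field of a strictly $K$-affinoid domain of dimension $m$.
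\begin{enumerate}
\item Any $r$ quadratic forms in more than $2^{m+d+2}r$ variables over $E$ have a non-trivial common zero over $E\otimes_KK'$, for some extension $K'/K$ of odd degree such that $E\otimes_KK'$ is a field.
\item We have $u(E)=2^{m+d+2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Noether normalization for affinoid algebras, we may view $E$ as a finite extension of $F(z_1,\ldots,z_d)$, of degree $g$, say. We apply the usual Tsen--Lang argument, as in \cite{Leep}. A choice of basis turns $r$ forms in $n$ variables over $E$ into $gr$ forms in $gn$ variables over $F(z_1,\ldots,z_d)$. We may assume that their coefficients are polynomials of degree at most $\delta$.

Substitute for each variable a polynomial with unknown coefficients, of degree less than $T$ in each $z_i$. This gives at most $gr(2T+\delta)^d$ quadratic forms in $gnT^d$ variables over $F$. If $n>2^{m+d+2}r$ and $T$ is large, Proposition \ref{prop-tate} applies with $\nu=2g$. The ring $F\otimes_KK'$ is the fraction field of the Tate algebra over $K'$, and $[K':K]$ is prime to $g$, so that $E\otimes_KK'$ is a field. This proves (1).

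By Springer's theorem, an anisotropic quadratic form remains anisotropic in every extension of odd degree \cite[VII.2.7]{Lam}. Thus (1) implies that $u(E)\leq2^{m+d+2}$.

For the converse, choose an integral regular scheme with function field $E$ that is finite and flat over a dense open subscheme of $\Spec A[1/t][z_1,\ldots,z_d]$. Its local ring at a closed point has dimension $m+d$, and its residue field is finite over $K$. Let $f_1,\ldots,f_{m+d}$ be a regular system of parameters, and let $q$ be a lift of an anisotropic form of dimension $4$ over the residue field. Taking residue forms successively along $f_1,\ldots,f_{m+d}$ shows that
$$q\otimes\langle1,f_1\rangle\otimes\cdots\otimes\langle1,f_{m+d}\rangle$$
is anisotropic over $E$. Its dimension is $2^{m+d+2}$.
\end{proof}

\para We end with two cases that the argument leaves open. Leep's theorem for algebraic function fields also holds for $p=2$, but our proof of Lemma \ref{lem-count} does not, and we do not know whether Theorem \ref{thm-main} extends to dyadic fields. It would also be interesting to treat affinoid varieties over $\mathbb C((t))$ and $\mathbb C_p$, where the expected values in dimension $m$ are $2^{m+1}$ and $2^m$. The threshold $w>2$ in Lemma \ref{lem-count} matches the $u$-invariant of a finite field, so these base fields require an additional idea.

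\begin{thebibliography}{99}
\bibitem{Andre} M.~Andr\'e. Localisation de la lissit\'e formelle. {\em Manuscripta Math.} 13 (1974), 297--307.

\bibitem{BLM} B.~J.~Birch, D.~J.~Lewis and T.~G.~Murphy. Simultaneous quadratic forms. {\em Amer. J. Math.} 84 (1962), 110--115.

\bibitem{CDLR} M.~D.~Choi, Z.~D.~Dai, T.~Y.~Lam and B.~Reznick. The Pythagoras number of some affine algebras and local algebras. {\em J. Reine Angew. Math.} 336 (1982), 45--82.

\bibitem{HHK} D.~Harbater, J.~Hartmann and D.~Krashen. Applications of patching to quadratic forms and central simple algebras. {\em Invent. Math.} 178 (2009), 231--263.

\bibitem{HB} D.~R.~Heath-Brown. Zeros of systems of $\mathfrak p$-adic quadratic forms. {\em Compos. Math.} 146 (2010), 271--287.

\bibitem{Hu} Y.~Hu. The Pythagoras number and the $u$-invariant of Laurent series fields in several variables. {\em J. Algebra} 426 (2015), 243--258.

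\bibitem{Kempf} G.~R.~Kempf. Instability in invariant theory. {\em Ann. of Math.} 108 (1978), 299--316.

\bibitem{Lam} T.~Y.~Lam. {\em Introduction to quadratic forms over fields}. Graduate Studies in Mathematics 67, American Mathematical Society, 2005.

\bibitem{Langton} S.~G.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. {\em Ann. of Math.} 101 (1975), 88--110.

\bibitem{Leep} D.~B.~Leep. The $u$-invariant of $p$-adic function fields. {\em J. Reine Angew. Math.} 679 (2013), 65--73.

\bibitem{Meh1} V.~Mehmeti. Patching over Berkovich curves and quadratic forms. {\em Compos. Math.} 155 (2019); arXiv:1711.00341.

\bibitem{Meh2} V.~Mehmeti. Patching over analytic fibers and the local-global principle. arXiv:1911.00146.

\bibitem{PS} R.~Parimala and V.~Suresh. The $u$-invariant of the function fields of $p$-adic curves. {\em Ann. of Math.} 172 (2010), 1391--1405.

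\bibitem{Sch} H.~Schoutens. {\em The use of ultraproducts in commutative algebra}. Lecture Notes in Mathematics 1999, Springer, 2010.

\bibitem{Stacks} The Stacks Project Authors. {\em The Stacks Project}. \texttt{https://stacks.math.columbia.edu}.

\bibitem{Val} P.~Valabrega. A few theorems on completion of excellent rings. {\em Nagoya Math. J.} 61 (1976), 127--133.
\end{thebibliography}

\end{document}
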